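\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\Real}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\nN}{\mathbf{n}}
\newcommand{\eE}{\mathbf{e}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}

\title{A Classification of Alexandrov Embedded Minimal Planar Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the complete Alexandrov embedded minimal surfaces in $\Real^3$ that have genus zero, finite total curvature and embedded ends. There is exactly one for each conformal type and each choice of necksizes obeying the strict polygon inequalities. Its Weierstrass data are the top singular vectors of a weighted Cauchy matrix. We also solve the Plateau problem at infinity in this class for generic forces, without assuming that they are coplanar, and we prove a uniqueness theorem in every genus.
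\end{abstract}

\maketitle

\section{Introduction}

In \cite{LR}, F. J. L\'opez and A. Ros show that the plane and the catenoid are the only complete embedded minimal planar domains in $\Real^3$ of finite total curvature. This is one ingredient in the classification of properly embedded minimal planar domains completed by W. H. Meeks, J. P\'erez and A. Ros \cite{MPR}. Compact pieces are far less rigid. J. Bernstein \cite{B} found sequences of compact embedded planar domains whose limits, in the sense of T. H. Colding and W. P. Minicozzi \cite{CM}, do not come from complete embedded ones. His examples seem instead to be modeled on complete immersed planar domains. He builds them variationally, in part because embeddedness is hard to read off from Weierstrass data.

This suggests two questions. Which complete planar domains appear when embeddedness is weakened to the one-sided form introduced by Alexandrov? Can that property be detected from the Weierstrass data? We answer both for surfaces with finite total curvature and embedded ends.

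Let $\overline M$ be a closed connected Riemann surface and let $M=\overline M\backslash\set{p_1,\ldots,p_k}$. A \emph{$k$-noid} is a complete, non-flat, conformal minimal immersion $X:M\to\Real^3$ of finite total curvature whose ends are embedded. It is \emph{Alexandrov embedded} if $\overline M$ is the oriented boundary of a compact connected three-manifold $\overline W$ and $X$ extends to a proper, orientation preserving, local diffeomorphism of $W=\overline W\backslash\set{p_1,\ldots,p_k}$ into $\Real^3$. We call $W$ a \emph{filling}. Let $\nN_j$ be the limit at $p_j$ of the normal pointing into $W$. The \emph{necksize} $a_j$ is the logarithmic growth of the $j$th end in the direction $\nN_j$, and its \emph{force} is $\FF_j=a_j\nN_j$. The forces sum to zero.

Let us recall what is known in genus zero. The basic examples are the catenoid and the symmetric $k$-noids of L. P. Jorge and W. H. Meeks \cite{JM}. C. Cos\'in and A. Ros \cite{CR} classified the Alexandrov embedded $k$-noids whose forces are \emph{coplanar}. These correspond to immersed polygonal disks having the forces as edges, and the proof depends on a plane of symmetry. For general forces, S. Kato, M. Umehara and K. Yamada \cite{KUY1,KUY2} reduced the period problem to algebraic equations and solved these for almost all forces, but with no control on embeddedness. To our knowledge, it was not known whether the space of all Alexandrov embedded $k$-noids of genus zero is connected. Our main result describes this space completely.

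\begin{thm}\label{MainThm}
Let $k\geq3$, let $p_1,\ldots,p_k$ be distinct points of the Riemann sphere and let $a_1,\ldots,a_k$ be real numbers.
\begin{enumerate}
\item There is an Alexandrov embedded $k$-noid with ends at the $p_j$ and necksizes $a_j$ if and only if
\begin{equation}\label{PolyEqn}
0<a_j<\sum_{l\neq j}a_l\qquad\text{for every }j.
\end{equation}
\item This $k$-noid is unique up to rotation and translation, and its Weierstrass data depend continuously on the $p_j$ and the $a_j$.
\end{enumerate}
Hence the moduli space of Alexandrov embedded $k$-noids of genus zero with labeled ends is the product of the moduli space $\mathcal M_{0,k}$ of $k$-pointed spheres with the cone \eqref{PolyEqn}. In particular, it is a connected manifold of dimension $3k-6$.
\end{thm}

The surfaces are explicit. For $\xi=(\alpha,\beta)^T\in\CC^2$ write $\hat\xi=(-\bar\beta,\bar\alpha)^T$. As we recall in Section \ref{PrelimSec}, a $k$-noid of genus zero with ends at $p_j\in\CC$ has spinor Weierstrass data $s=\sum_j\xi_j/(z-p_j)$, where $\xi_j\in\CC^2$. Its periods vanish exactly when there are real numbers $\gamma_j$ with
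\begin{equation}\label{PeriodEqn}
\sum_{l\neq j}\frac{\xi_l}{p_j-p_l}=\gamma_j\hat\xi_j,\qquad j=1,\ldots,k.
\end{equation}

\begin{thm}\label{CriterionThm}
Let $k\geq3$. A non-zero solution of \eqref{PeriodEqn} defines an unbranched, Alexandrov embedded $k$-noid if and only if every $\gamma_j$ is positive and the matrix
\begin{equation}\label{TEqn}
T_{jl}=\frac{1}{\sqrt{\gamma_j\gamma_l}\,(p_j-p_l)}\quad(j\neq l),\qquad T_{jj}=0,
\end{equation}
has operator norm one.
\end{thm}

For positive $\gamma_j$, equation \eqref{PeriodEqn} says that $1$ is a singular value of $T$. Thus Alexandrov embeddedness says that it is the \emph{largest} singular value. Using this criterion we solve the problem of prescribing the forces, which is the Plateau problem at infinity of \cite{CR}:

\begin{thm}\label{ForceThm}
Let $k\geq3$ and let $\FF_1,\ldots,\FF_k\in\Real^3$ sum to zero. Suppose that
\begin{equation}\label{GenericEqn}
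\FF_l\times\sum_{j\in I}\FF_j\neq0\qquad\text{whenever } l\notin I\text{ and }1\leq|I|\leq k-2.
\end{equation}
Then there is an Alexandrov embedded $k$-noid of genus zero with these forces. For almost every choice of forces there are at least $(k-2)!$ of them, counted with labeled ends and up to translation.
\end{thm}

The uniqueness in Theorem \ref{MainThm} does not depend on the genus:

\begin{thm}\label{UniqueThm}
Let $X$ and $X'$ be Alexandrov embedded $k$-noids defined on the same punctured Riemann surface. Suppose that they induce the same spin structure, have the same necksizes, and that the $\nN_j$ of $X$ are not all parallel. Then $X$ and $X'$ differ by a rotation and a translation.
\end{thm}

Finally, Proposition \ref{LimitProp} shows that any finite subset of a plane is the singular set of a sequence of complete Alexandrov embedded planar domains collapsing to that plane. For two points the limit is the plane of multiplicity three found in \cite[Theorem 1.2]{B}.

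The necessity in Theorem \ref{CriterionThm} comes from extending holomorphic spinors on $M$ to harmonic spinors on $W$. This is E. Witten's method \cite{W}. It was applied to compact domains by O. Hijazi, S. Montiel and X. Zhang \cite{HMZ}, and to asymptotically flat half-spaces by S. Almaraz, E. Barbosa and L. L. de Lima \cite{ABL}. What is new here is that the boundary term at infinity is exactly the quadratic form of the period problem. For the converse we prove a Perron--Frobenius property of $T$ and deform from a known example. The necksizes are prescribed by a convexity argument like J. F. C. Kingman's for positive matrices \cite{K}. The idea of using conformal type and necksizes as coordinates appears, for constant mean curvature surfaces, in work of R. Kusner \cite{Ku}.

We point out the limits of these results. Each end of a filling resembles a half-space, whereas the complement of an embedded surface with three or more ends has ends resembling slabs. So nothing is claimed about such surfaces. We also prove no existence theorem in positive genus, and we do not decide which forces violating \eqref{GenericEqn} occur.

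\section{Preliminaries}\label{PrelimSec}

Let $\eE_1,\eE_2,\eE_3$ be the standard basis of $\Real^3$ and $B_R$ the open ball of radius $R$ about the origin. For $x\in\Real^3$ set
\begin{equation*}
\sigma(x)=\begin{pmatrix}x_3&x_1-ix_2\\x_1+ix_2&-x_3\end{pmatrix},\qquad\sigma_i=\sigma(\eE_i).
\end{equation*}
A star denotes the conjugate transpose. The vector $\hat\xi$ is orthogonal to $\xi$ and has the same length, and applying the hat twice gives $-\xi$. The row vector $\hat\xi^*=(-\beta,\alpha)$ depends complex linearly on $\xi$. The matrices that commute with the hat are the real multiples of elements of $SU(2)$.

We use the spinor form of the Weierstrass representation; see R. Kusner and N. Schmitt \cite{KS}. A $k$-noid determines a spin structure on $\overline M$, that is, a square root $S$ of the canonical bundle. Let $\mathcal H$ be the space of meromorphic sections of $S$ with at most simple poles at the $p_j$ and no other poles. By Riemann--Roch, $\dim\mathcal H=k$. There is a pair $s=(s_1,s_2)^T$ of linearly independent elements of $\mathcal H$, with no common zero and with a pole at each $p_j$, so that in a local coordinate
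\begin{equation}\label{WeierEqn}
\sigma(dX)=s\hat s^*\,dz+\hat ss^*\,d\bar z.
\end{equation}
Conversely, such a pair defines a $k$-noid whenever the right side is exact. The induced metric is $|s|^4|dz|^2$. Multiplying $s$ by an element of $SU(2)$ rotates $X$, and multiplying by a real number dilates it. Let $\nN$ be the unit normal with $\sigma(\nN)s=s$. Taking $s=(1,0)^T$ shows that $\nN$ is opposite to the normal given by the orientation of $M$. So $\nN$ points into any filling.

Fix a coordinate $z$ centered at each $p_j$. For $f\in\mathcal H$ and for the pair $s$ write
\begin{equation*}
f=\frac{u_j}{z}+w_j+O(z),\qquad s=\frac{\xi_j}{z}+\zeta_j+O(z).
\end{equation*}

\begin{lem}\label{PeriodLem}
Suppose $\xi_j\neq0$. The period of \eqref{WeierEqn} around $p_j$ vanishes if and only if $\zeta_j=\gamma_j\hat\xi_j$ with $\gamma_j$ real. In that case
\begin{equation}\label{ForceEqn}
a_j=2\gamma_j|\xi_j|^2,\qquad\sigma(\FF_j)=2\gamma_j(\xi_j\xi_j^*-\hat\xi_j\hat\xi_j^*)=-2\Res_{p_j}s\hat s^*.
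\end{equation}
\end{lem}
\begin{proof}
Write $\zeta_j=b\xi_j+\gamma\hat\xi_j$ with $b,\gamma\in\CC$. The residue of $s\hat s^*$ is
\begin{equation*}
\xi_j\hat\zeta_j^*+\zeta_j\hat\xi_j^*=2b\,\xi_j\hat\xi_j^*-\gamma(\xi_j\xi_j^*-\hat\xi_j\hat\xi_j^*).
\end{equation*}
The period vanishes exactly when this is Hermitian, that is, when $b=0$ and $\gamma$ is real. The residue is then $-\gamma|\xi_j|^2\sigma(\nN_j)$. So the logarithmic term of $X$ is $-2\gamma|\xi_j|^2\nN_j\log|z|$, while $|X|$ is comparable to $1/|z|$.
\end{proof}

We call the $\gamma_j$ the \emph{weights}. Given positive weights, define a Hermitian form on $\mathcal H$ by
\begin{equation*}
Q(f)=\sum_j\left(\gamma_j|u_j|^2-\gamma_j^{-1}|w_j|^2\right).
\end{equation*}
If $z=\kappa z'+O(z'^2)$, then in the coordinate $z'$ the numbers $u_j,w_j,\gamma_j$ become $\kappa^{-1/2}u_j$, $\kappa^{1/2}w_j$, $|\kappa|\gamma_j$. So $Q$ does not depend on the coordinates. For the weights of $s$ itself, Lemma \ref{PeriodLem} gives
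\begin{equation}\label{NullEqn}
Q(s_1)+Q(s_2)=0.
\end{equation}

Call $R$ \emph{large} for $X$ if the part of $X$ outside $B_R$ consists of $k$ embedded annuli, each meeting every sphere $\partial B_\rho$, $\rho\geq R$, transversally in one circle. Let $U_j$ be the closed region outside $B_R$ lying on the $\nN$ side of the $j$th annulus.

\begin{lem}\label{EndLem}
If $R$ is large and $W$ is a filling, then $\set{|X|\geq R}\subset W$ has $k$ components, and $X$ maps them diffeomorphically onto $U_1,\ldots,U_k$.
\end{lem}
\begin{proof}
The proper function $|X|$ has no critical points in this set, either on $W$ or on $M$. So the set is a product. As $W$ has $k$ ends, each containing one end of $M$, every level set has $k$ components with one boundary circle each. A compact connected surface immersed in a sphere, whose boundary is one embedded circle, is one of the two disks bounded by that circle. Indeed, over each open disk the immersion is a trivial covering, and the closure of the sheet adjacent to the boundary is both open and closed.
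\end{proof}

\section{Harmonic extension of spinors}

In this section the genus is arbitrary.

\begin{thm}\label{IneqThm}
If $X$ is an Alexandrov embedded $k$-noid, then:
\begin{enumerate}
\item\label{Ineq1} every weight $\gamma_j$ is positive;
\item\label{Ineq2} $Q\geq0$ on $\mathcal H$, and $Q(f)=0$ exactly when $f$ is a linear combination of $s_1$ and $s_2$;
\item\label{Ineq3} $S$ has no non-zero holomorphic section, so $f\mapsto(u_1,\ldots,u_k)$ is an isomorphism from $\mathcal H$ to $\CC^k$.
\end{enumerate}
\end{thm}
\begin{proof}
Give $W$ the complete flat metric induced by $X$. A spinor on $W$ is a map $\psi:W\to\CC^2$, and the Dirac operator is $D=\sum_i\sigma_i\partial_i$. Put $\Theta=\sigma(dX)$ and
\begin{equation*}
\mathcal N(\chi,\psi)=\int_W\sum_i(\partial_i\chi)^*\partial_i\psi-(D\chi)^*D\psi.
\end{equation*}
Since $\sigma_i\sigma_j=\delta_{ij}+\sqrt{-1}\sum_l\epsilon_{ijl}\sigma_l$, the integrand is the exterior derivative of the two-form $i\chi^*\Theta\wedge d\psi$. Along $M$ we split a spinor into the components $f_\psi=\hat s^*\psi$ and $h_\psi=s^*\psi$. The row $\hat s^*$ is holomorphic and $s^*$ is antiholomorphic. Hence, by \eqref{WeierEqn},
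\begin{equation}\label{BdryEqn}
\chi^*\Theta\wedge d\psi=\bar h_\chi\,dz\wedge df_\psi+\bar f_\chi\,d\bar z\wedge dh_\psi\qquad\text{on }M.
\end{equation}

Fix $f\in\mathcal H$ and numbers $t_1,\ldots,t_k\in\CC$. Let $c_j\in\CC^2$ be determined by $\hat\xi_j^*c_j=u_j$ and $\xi_j^*c_j=t_j$. Near $p_j$,
\begin{equation}\label{ConstEqn}
f_{c_j}=\frac{u_j}{z}-\gamma_jt_j+O(z),\qquad\bar h_{c_j}=\frac{\bar t_j}{z}+\gamma_j\bar u_j+O(z).
\end{equation}
So $\phi=(f-f_{c_j})\hat s/|s|^2$ is a smooth function of $z$ that vanishes at $p_j$. Extend $\phi$ to $U_j$ so that $|\phi|=O(|X|^{-1})$, $|\nabla\phi|=O(|X|^{-2})$, and $\phi=0$ on a solid cone about $\nN_j$. By Lemma \ref{EndLem}, there is a smooth spinor $\psi$ on $W$ with $f_\psi=f$ on $M$ and $\psi=c_j+\phi$ far out on the $j$th end. Note that $\nabla\psi\in L^2$.

We first compute $\mathcal N(\psi,\psi)$, by applying Stokes' theorem to $\set{|X|\leq\rho}$. As $f$ is holomorphic, \eqref{BdryEqn} gives $\psi^*\Theta\wedge d\psi=-d(\bar fh_\psi\,d\bar z)$ on $M$. On the $j$th spherical cap,
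\begin{equation*}
\psi^*\Theta\wedge d\psi=-d(c_j^*\Theta\phi)+O(\rho^{-3}).
\end{equation*}
Let $\Gamma_j$ be the common boundary of this cap and $M\cap\set{|X|\leq\rho}$, oriented clockwise about $p_j$. On it, $c_j^*\Theta\phi=\bar h_{c_j}f_\phi\,dz+\bar f_{c_j}h_\phi\,d\bar z$. Thus, up to $o(1)$, the $j$th end contributes
\begin{equation*}
i\int_{\Gamma_j}c_j^*\Theta\phi-\bar fh_\psi\,d\bar z=i\int_{\Gamma_j}\bar h_{c_j}(f-f_{c_j})\,dz-h_{c_j}\bar f\,d\bar z-\bar f_\phi h_\phi\,d\bar z.
\end{equation*}
The last term tends to zero, because $f_\phi$ and $h_\phi$ are bounded in the coordinate $z$. The other terms equal $2\pi\left(2\re\Res\bar h_{c_j}f-\Res\bar h_{c_j}f_{c_j}\right)$. By \eqref{ConstEqn},
\begin{equation}\label{MassEqn}
\mathcal N(\psi,\psi)=2\pi\sum_j\left(\gamma_j|u_j|^2+\gamma_j|t_j|^2+2\re\bar t_jw_j\right).
\end{equation}

We next show that this is non-negative. Let $\mathcal C$ be the space of smooth, compactly supported spinors $\chi$ on $W$ with $f_\chi=0$ on $M$. By \eqref{BdryEqn}, $\mathcal N(\chi,\chi)=\mathcal N(\chi,\psi)=0$ for $\chi\in\mathcal C$. We claim that $D\mathcal C$ is dense in $L^2$. Suppose $\vartheta\in L^2$ is orthogonal to it. Then $\vartheta$ is a weak solution of $D\vartheta=0$ with the adjoint boundary condition $h_\vartheta=0$. This condition, $\sigma(\nN)\vartheta=-\vartheta$, is a local elliptic boundary condition for $D$, so $\vartheta$ is smooth up to the boundary; see \cite[Section 7]{BB}. For a cutoff function $\beta$, \eqref{BdryEqn} gives $\mathcal N(\beta\vartheta,\beta\vartheta)=0$. That is,
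\begin{equation*}
\int_W|\nabla(\beta\vartheta)|^2=\int_W|\nabla\beta|^2|\vartheta|^2.
\end{equation*}
Letting $\beta\to1$ with $\sup|\nabla\beta|\to0$ shows that $\vartheta$ is constant. It lies in $L^2$, so it is zero. This proves the claim.

Hence there are $\psi_m\in\psi+\mathcal C$ with $D\psi_m\to0$ in $L^2$, and
\begin{equation*}
\mathcal N(\psi,\psi)=\mathcal N(\psi_m,\psi_m)=\lim_{m\to\infty}\int_W|\nabla\psi_m|^2\geq0.
\end{equation*}
Suppose equality holds. On the cone in the $j$th end, $\psi_m-c_j$ vanishes far out. Hardy's inequality along rays gives $\psi_m\to c_j$ in $L^2_{loc}$ there. By the Poincar\'e inequality, $\psi_m\to c_j$ in $H^1_{loc}(W)$. So all the $c_j$ equal one vector $c$, and taking traces gives $f=\hat s^*c$.

Now take $f=0$, $t_j=1$ and all other $t_l=0$. Equality would give $c\neq0$ with $\hat s^*c=0$, which is impossible since $s_1$ and $s_2$ are independent. So \eqref{MassEqn} is positive, which is Item \eqref{Ineq1}. For general $f$ take $t_j=-w_j/\gamma_j$. Then \eqref{MassEqn} equals $2\pi Q(f)$. So $Q\geq0$, with equality only on the span of $s_1$ and $s_2$, and \eqref{NullEqn} completes Item \eqref{Ineq2}. Finally, if every $u_j$ vanishes, then $Q(f)\geq0$ forces every $w_j$ to vanish. We are then in the equality case with all $c_j=0$, so $f=0$. This is Item \eqref{Ineq3}.
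\end{proof}

\section{Ground states}\label{GroundSec}

In this section $\overline M$ is the Riemann sphere and the $p_j$ lie in $\CC$. The elements of $\mathcal H$ are the functions $f=\sum_ju_j/(z-p_j)$, multiplied by $\sqrt{dz}$. So $w=\Omega u$, where $\Omega_{jl}=1/(p_j-p_l)$ for $j\neq l$ and $\Omega_{jj}=0$. Loops around the ends generate the homology of $M$, so by Lemma \ref{PeriodLem} the period problem is \eqref{PeriodEqn}.

We regard $k$-tuples of numbers as diagonal matrices, and we let $k\times k$ matrices act componentwise on $k$-tuples of vectors in $\CC^2$. Suppose the weights are positive. The matrix \eqref{TEqn} is $T=\gamma^{-1/2}\Omega\gamma^{-1/2}$, and
\begin{equation}\label{QTEqn}
Q(f)=|x|^2-|Tx|^2,\qquad x=\gamma^{1/2}u.
\end{equation}
In terms of $\eta=\gamma^{1/2}\xi$, equations \eqref{PeriodEqn} and \eqref{ForceEqn} read
\begin{equation}\label{EtaEqn}
T\eta=\hat\eta,\qquad a_j=2|\eta_j|^2.
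\end{equation}
As $T$ is skew-symmetric, $T^*=-\overline T$. It follows that the solutions of $T\eta=\hat\eta$ are exactly the pairs $\eta=(x,-\overline{Tx})$ with $x$ in
\begin{equation*}
V=\ker(1-T^*T).
\end{equation*}
Both components of $\eta$ lie in $V$. They are orthogonal and have the same length.

\begin{defn}
A \emph{ground state} is a non-zero solution of \eqref{PeriodEqn} whose weights are positive and satisfy $\|T\|=1$.
\end{defn}

Equivalently, the weights are positive and $Q\geq0$. So the notion does not depend on the choice of coordinate. Since $\|T\|$ is homogeneous of degree $-1$ in $\gamma$, ground states exist for any points $p_j$ and any positive weights, after scaling the weights.

\begin{prop}\label{PFProp}
Let $\xi$ be a ground state.
\begin{enumerate}
\item\label{PF1} No $\xi_j$ vanishes and $s$ has no zero. So $s$ defines a $k$-noid.
\item\label{PF2} $\dim V=2$. The ground states with the same points and weights are the $B\xi$, where $B$ is a positive multiple of an element of $SU(2)$.
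\item\label{PF3} If $k\geq3$, then the $\nN_j$ are not all parallel.
\end{enumerate}
\end{prop}
\begin{proof}
If $\xi_j=0$, then by \eqref{PeriodEqn} $s$ vanishes at $p_j$. So if Item \eqref{PF1} fails, the pair of sections $s$ vanishes at some point $z_0$ of the sphere. Let $F$ be a M\"obius transformation with its pole at $z_0$. Then $Fs_1,Fs_2\in\mathcal H$. At a point $p_j\neq z_0$,
\begin{equation*}
Fs=\frac{F(p_j)\xi_j}{z-p_j}+\left(\gamma_jF(p_j)\hat\xi_j+F'(p_j)\xi_j\right)+O(z-p_j).
\end{equation*}
As $\hat\xi_j\perp\xi_j$, this point contributes $-\gamma_j^{-1}|F'(p_j)|^2|\xi_j|^2$ to $Q(Fs_1)+Q(Fs_2)$. If $p_j=z_0$, then $Fs$ has no pole at $p_j$, and the contribution is at most zero. Some $\xi_j$ is non-zero, so $Q(Fs_1)+Q(Fs_2)<0$. This contradicts $Q\geq0$ and proves Item \eqref{PF1}.

If $\dim V\geq3$, there is a non-zero $x\in V$ with $x_1=(Tx)_1=0$. This gives a ground state with $\xi_1=0$, contrary to Item \eqref{PF1}. So $\dim V=2$, and the solutions form a real vector space of dimension four. The $B\xi$ already fill such a space, which proves Item \eqref{PF2}.

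Suppose the $\nN_j$ are parallel. After a rotation, each $\eta_j$ lies on a coordinate axis of $\CC^2$. Put $v_j=1$ if it lies on the first axis and $v_j=-1$ otherwise. For real $\tau$ let $T_\tau=e^{\tau v}Te^{\tau v}$, which is the matrix \eqref{TEqn} for the weights $e^{-2\tau v}\gamma$. The first component of $\eta$ is supported where $v=1$ and its image under $T$ is supported where $v=-1$. The reverse holds for the second component. Hence $T_\tau\eta=\hat\eta$ for all $\tau$, and $1$ is always a singular value of $T_\tau$ of multiplicity at least two. By Item \eqref{PF2}, the closed set of $\tau$ with $\|T_\tau\|=1$ is also open, so it is all of $\Real$. But when $k\geq3$ two of the $v_j$ agree, and the corresponding entry of $T_\tau$ is unbounded. This proves Item \eqref{PF3}.
\end{proof}

\begin{prop}\label{NeckProp}
If the $a_j$ satisfy \eqref{PolyEqn}, then there is a ground state with necksizes $a_j$. When the $p_j$ and $a_j$ range over a compact set of admissible values, its weights may be chosen in a compact subset of $(0,\infty)^k$.
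\end{prop}
\begin{proof}
For $t\in\Real^k$ put $\lambda(t)=\log\|e^t\Omega e^t\|$. Adding a constant $c$ to every $t_j$ adds $2c$ to $\lambda$. By Proposition \ref{PFProp}, the top singular value always has multiplicity two, so $\lambda$ is smooth. Where $\lambda(t)=0$, let $\eta$ be a ground state with weights $e^{-2t}$. The first variation formula for singular values gives
\begin{equation*}
\partial_j\lambda=2|\eta_j|^2/|\eta|^2.
\end{equation*}
Set $b_j=2a_j/\sum_la_l$. Then $0<b_j<1$ and $\sum_jb_j=2$, so $\lambda(t)-\sum_jb_jt_j$ is unchanged by adding constants to $t$. If $t_1\geq t_2\geq\cdots\geq t_k$, then $\lambda(t)\geq t_1+t_2+\log|\Omega_{12}|$, and so
\begin{equation*}
\lambda(t)-\sum_jb_jt_j\geq(1-b_1)(t_1-t_2)+\sum_{j\geq3}b_j(t_2-t_j)+\log|\Omega_{12}|.
\end{equation*}
The same holds for every ordering. Hence this function is proper modulo constants, locally uniformly in the $p_j$ and $a_j$. It has a minimum at some $t$ with $\lambda(t)=0$. There $|\eta_j|^2$ is proportional to $a_j$, and we scale $\eta$ so that $2|\eta_j|^2=a_j$.
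\end{proof}

\section{Deforming the filling}

We show that Alexandrov embeddedness persists along families. The idea is standard and goes back, for embedded surfaces, to \cite{LR}. We begin with a collar of definite width.

\begin{lem}\label{CollarLem}
Suppose the principal curvatures of an Alexandrov embedded $k$-noid are at most $1/(2\delta)$ in absolute value. Then the inward normal segments of length $\delta$ exist and are pairwise disjoint in $W$.
\end{lem}
\begin{proof}
The distance from a point of $M$ to the cut locus, measured along the inward normal, is positive and continuous. By Lemma \ref{EndLem} it tends to infinity along the ends. If the lemma fails, it therefore has a minimum $\tau\leq\delta$. There are no focal points at this distance. So there are normal segments of length $\tau$, from distinct points $x,y\in M$, with a common endpoint.

The shorter normal segments issuing from small neighborhoods of $x$ and $y$ sweep out disjoint sets. Hence the two parallel surfaces at distance $\tau$ are tangent at the common endpoint, and each lies on the far side of the other. If $\pm\kappa$ are the principal curvatures of $M$, a parallel surface has mean curvature $2\tau\kappa^2/(1-\tau^2\kappa^2)$, directed away from $M$. By the strong maximum principle, the two parallel surfaces coincide and are minimal. So $\kappa$ vanishes near $x$ and $X$ is flat, a contradiction.
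\end{proof}

\begin{prop}\label{DeformProp}
Let $X_t$, $0\leq t\leq1$, be $k$-noids of genus zero whose data $p_j$ and $\xi_j$ depend continuously on $t$. If $X_0$ is Alexandrov embedded, then so is $X_1$.
\end{prop}
\begin{proof}
Choose the constants of integration continuously. No $\xi_j$ vanishes and $s$ has no zeros. So, by compactness, there are $R>\delta>0$ such that $R$ is large for every $X_t$ and every $X_t$ satisfies the curvature bound of Lemma \ref{CollarLem}.

Suppose $X_t$ has a filling $W$, and let $t'$ be close to $t$. Identify the two domains by a diffeomorphism close to the identity. Then $X_{t'}-X_t$ is small in $C^1$ on $M\cap\set{|X_t|\leq4R}$. Extend this difference to the collar of Lemma \ref{CollarLem} so that it is constant along normal segments, cut it off within the collar, and add it to $X_t$. The result is a map $Y$ on $W\cap\set{|X_t|\leq3R}$ that is $C^1$ close to $X_t$ and equals $X_{t'}$ on $M$. In particular, $Y$ is a local diffeomorphism.

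The set $\set{|Y|\leq2R}$ is a compact manifold with corners, having $k$ faces mapped into $\partial B_{2R}$. As in Lemma \ref{EndLem}, each face is mapped diffeomorphically onto the disk on the $\nN$ side of the corresponding end of $X_{t'}$. Attach to these faces the parts of the regions $U_j$ of $X_{t'}$ that lie outside $B_{2R}$. This gives a filling of $X_{t'}$. The permitted size of $|t'-t|$ depends only on $R$, $\delta$ and the family, so finitely many such steps reach $t=1$.
\end{proof}

\section{Concluding the Proof}

We can now prove the classification. We begin with the criterion.

\begin{proof}[Proof of Theorem \ref{CriterionThm}]
By Theorem \ref{IneqThm} and \eqref{QTEqn}, an Alexandrov embedded $k$-noid of genus zero is a ground state.

Conversely, the set of pairs $(p,\gamma)$ with $\|T\|=1$ is path connected. Indeed, it is homeomorphic to the product of the configuration space of $k$ points in $\CC$ with an open simplex. By Proposition \ref{PFProp}, the spaces $V$ form a vector bundle over this set. So any two ground states are joined by a path of ground states, each of which defines a $k$-noid. For every $k\geq3$ there is an Alexandrov embedded $k$-noid of genus zero, for instance the Jorge--Meeks surface \cite{JM,CR}. It is a ground state by the first paragraph. By Proposition \ref{DeformProp}, every ground state is Alexandrov embedded.
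\end{proof}

\begin{proof}[Proof of Theorem \ref{UniqueThm}]
By Item \eqref{Ineq3} of Theorem \ref{IneqThm}, there is a matrix $\Omega$ with $w=\Omega u$ for all $f\in\mathcal H$. It is the same for $X$ and $X'$. Define $T$ and $\eta$ from $X$ as in Section \ref{GroundSec}, and $T'$ from $X'$. Then \eqref{QTEqn} and \eqref{EtaEqn} hold. By Theorem \ref{IneqThm}, $\|T\|=\|T'\|=1$, and $\ker(1-T^*T)$ is spanned by the two components of $\eta$.

Put $v_j=\frac12\log(\gamma_j/\gamma_j')$ and, for complex $\tau$, $T_\tau=e^{\tau v}Te^{\tau v}$. Then $T_0=T$, $T_1=T'$, and $\|T_\tau\|$ depends only on $\re\tau$. By the three lines theorem, $\|T_\tau\|\leq1$ on the strip $0\leq\re\tau\leq1$. So the holomorphic function
\begin{equation*}
G(\tau)=\sum_j\hat\eta_j^*(T_\tau\eta)_j
\end{equation*}
satisfies $|G|\leq|\eta|^2=G(0)$ there. As $T\eta=\hat\eta$ and $T^*\hat\eta=\eta$, we have $G'(0)=\sum_jv_ja_j$. Hence $\sum_jv_ja_j\leq0$. Exchanging $X$ and $X'$ gives the opposite inequality, so $G'(0)=0$. By Hopf's lemma applied to $\re G$, the function $G$ is constant. Equality in the Cauchy--Schwarz inequality then gives $T_\tau\eta=\hat\eta$ on the strip.

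Differentiating at $\tau=0$ gives $Tv\eta=-v\hat\eta$, so $|Tv\eta|=|v\eta|$. Thus both components of $v\eta$ lie in $\ker(1-T^*T)$. That is, there is a $2\times2$ matrix $A$ with $v_j\eta_j=A\eta_j$ for every $j$. Suppose $v\neq0$. Since $\sum_jv_ja_j=0$, the $v_j$ are not all equal. So $A$ has two distinct eigenvalues, and each $\eta_j$ lies on one of two lines. The $\nN_j$ then take only two values. These are opposite because $\sum_ja_j\nN_j=0$, contrary to hypothesis.

Therefore $\gamma=\gamma'$, and Item \eqref{Ineq2} of Theorem \ref{IneqThm} gives $s'=Bs$ for a constant matrix $B$. By Lemma \ref{PeriodLem}, $B$ commutes with the hat on $\xi_1$, hence also on $\hat\xi_1$, and so on all of $\CC^2$. As the necksizes agree, $B\in SU(2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
The necksizes are positive by Theorem \ref{IneqThm}. The forces sum to zero and are not all parallel, by Theorem \ref{CriterionThm} and Item \eqref{PF3} of Proposition \ref{PFProp}. This gives \eqref{PolyEqn}. Existence follows from Proposition \ref{NeckProp} and Theorem \ref{CriterionThm}. The sphere has only one spin structure, so uniqueness follows from Theorem \ref{UniqueThm}. Continuity follows from uniqueness and the bound on the weights in Proposition \ref{NeckProp}.
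\end{proof}

\section{Constructions}

We use the classification to construct surfaces with prescribed forces, and then singular limits. All $k$-noids in this section have genus zero and are Alexandrov embedded. The first step is a compactness property.

\begin{lem}\label{ProperLem}
Suppose the forces of a sequence of $k$-noids converge to vectors satisfying \eqref{GenericEqn}. Then, after reparametrizing, a subsequence of their Weierstrass data converges to the data of a $k$-noid.
\end{lem}
\begin{proof}
After applying M\"obius transformations and passing to a subsequence, $p_1,p_2,p_3$ are fixed and every $p_j$ converges in $\CC$. The limiting necksizes satisfy \eqref{PolyEqn}. So if the limits of the $p_j$ are distinct, the claim follows from Theorem \ref{MainThm}.

Otherwise, let $I$ be the set of all indices with a given limit, chosen so that $|I|\geq2$. Its complement also has at least two elements. Put $c_{jl}=|\xi_j||\xi_l|/|p_j-p_l|$. As $|T_{jl}|\leq1$, we have $c_{jl}\leq\frac12\sqrt{a_ja_l}$, so we may assume that the $c_{jl}$ converge. For distinct $i,i'\in I$ and distinct $j,j'\notin I$,
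\begin{equation*}
c_{ij}c_{i'j'}=c_{ii'}c_{jj'}\frac{|p_i-p_{i'}||p_j-p_{j'}|}{|p_i-p_j||p_{i'}-p_{j'}|}\to0.
\end{equation*}
Consider the pairs $(i,j)$ with $i\in I$, $j\notin I$ and $c_{ij}\not\to0$. Any two of them share an index, so there is one index $l$ that belongs to all of them. By \eqref{ForceEqn} and \eqref{PeriodEqn},
\begin{equation*}
-\frac12\sigma\Big(\sum_{i\in I}\FF_i\Big)=\sum_{i\in I,\,j\notin I}\frac{\xi_i\hat\xi_j^*+\xi_j\hat\xi_i^*}{p_i-p_j}=\xi_l\hat b^*+b\,\hat\xi_l^*+o(1)
\end{equation*}
for some $b\in\CC^2$. Multiply on the left by $\hat\xi_l^*/|\xi_l|$ and on the right by $\xi_l/|\xi_l|$. This kills the first two terms on the right, so the component of $\sum_{i\in I}\FF_i$ orthogonal to $\nN_l$ tends to zero. The same is true for the sum over the complement of $I$. Removing $l$ from whichever of the two sets contains it, we contradict \eqref{GenericEqn}.
\end{proof}

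Next we choose convenient coordinates on the space of $k$-noids. Put $m=k-1$ and rotate so that $\nN_k=\eE_3$. There is a unique coordinate $z$ with $p_k=\infty$, $\sum_{j\leq m}p_j=0$ and, for a choice of sign of $s$,
\begin{equation*}
s=\binom10+\sum_{j=1}^m\frac{1}{z-p_j}\binom{\alpha_j}{\beta_j}.
\end{equation*}
From now on $p$ and $\gamma$ denote the first $m$ points and weights, and $\Omega_0$, $T_0$ denote the corresponding $m\times m$ matrices. The period conditions at $p_1,\ldots,p_m$ are
\begin{equation}\label{LinearEqn}
1+(\Omega_0\alpha)_j=-\gamma_j\bar\beta_j,\qquad(\Omega_0\beta)_j=\gamma_j\bar\alpha_j.
\end{equation}
Let $\mathcal U$ be the open set of pairs $(p,\gamma)$ with $\gamma_j>0$ and $\|T_0\|<1$. On $\mathcal U$, the real linear system \eqref{LinearEqn} has a unique solution.

We claim that $\mathcal U$ parametrizes the $k$-noids with $\nN_k=\eE_3$, up to translation. If a ground state had $\|T_0\|=1$, then a top singular vector of $T_0$, extended by zero, would give a ground state with $\xi_k=0$. This is excluded by Proposition \ref{PFProp}. Conversely, let $(p,\gamma)\in\mathcal U$. As $\gamma_k$ runs from $0$ to $\infty$, the norm $\|T\|$ runs from $\infty$ to $\|T_0\|$. So it equals one for some $\gamma_k$. After a rotation and a dilation, the resulting ground state is the solution of \eqref{LinearEqn}. This proves the claim.

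\begin{proof}[Proof of Theorem \ref{ForceThm}]
Write $\FF_j=(h_j,v_j)\in\CC\times\Real$ for $j\leq m$. By \eqref{ForceEqn} and \eqref{LinearEqn},
\begin{equation}\label{HVEqn}
h_j=4\gamma_j\bar\alpha_j\beta_j=4\beta_j(\Omega_0\beta)_j,\qquad v_j=2\gamma_j\left(|\alpha_j|^2-|\beta_j|^2\right).
\end{equation}
This defines a smooth map $\Phi$ from $\mathcal U$ to the space of $(h,v)$ with $\sum h_j=0$ and $\sum v_j<0$. Both spaces have dimension $3m-2$. Condition \eqref{GenericEqn} removes a set of codimension two from the target, and so leaves a connected open set. By Lemma \ref{ProperLem}, $\Phi$ is proper over this set and has a degree there. By Sard's theorem, it suffices to show that the degree is $\pm(m-1)!$.

Fix $(h,v)$ satisfying \eqref{GenericEqn}, with every $h_j$ real and $v_j=-2b_j<0$. For $\delta>0$, the point $(\delta h,v)$ also satisfies \eqref{GenericEqn}. Let $\Phi_\delta(p,\gamma)$ be $\Phi(p/\delta,\gamma)$ with its first component divided by $\delta$. It is computed by replacing $\Omega_0$ with $\delta\Omega_0$ in \eqref{LinearEqn}, and its first component is $4\beta\,\Omega_0\beta$. Thus $\Phi_\delta$ is continuous on $\set{\delta\geq0,\ \delta\|T_0\|<1}$, and
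\begin{equation*}
\Phi_0(p,\gamma)=\Big(\sum_{l\neq j}\frac{4}{\gamma_j\gamma_l(p_j-p_l)},\ -\frac{2}{\gamma_j}\Big)_{j\leq m}.
\end{equation*}

We claim that the solutions of $\Phi_\delta=(h,v)$ with $0\leq\delta\leq1$ form a compact set. By Lemma \ref{ProperLem}, we need only consider a sequence with $\delta\to0$. By \eqref{HVEqn}, $\gamma_j|\beta_j|^2\to b_j$ and $|\alpha_j|=O(\delta|\beta_j|)$. As $\delta\|T_0\|<1$, the numbers $\delta|\beta_j\beta_l|/|p_j-p_l|$ are bounded. Multiplying the first equation of \eqref{LinearEqn} by $\beta_j$ now gives $\beta_j\to-b_j$, and so $\gamma_j\to1/b_j$. It remains to control the points, which satisfy
\begin{equation}\label{BalanceEqn}
\sum_{l\neq j}\frac{4\beta_j\beta_l}{p_j-p_l}=h_j.
\end{equation}
If the least distance between them tends to zero, rescale by it. In the limit we obtain at least two distinct points $q_j$ with $\sum_{l\neq j}b_jb_l/(q_j-q_l)=0$. Multiplying by $q_j$ and summing gives $\sum_{j<l}b_jb_l=0$, which is false. If the points are unbounded, sum \eqref{BalanceEqn} over those that stay a bounded distance from $p_1$. This shows that a proper partial sum of the $h_j$ vanishes, contrary to \eqref{GenericEqn} with $l=k$. This proves the claim. So the degree of $\Phi$ is the degree of $\Phi_0$ at $(h,v)$.

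We count the solutions for $\Phi_0$ by the usual argument for master functions; compare \cite{V}. They have $\gamma_j=1/b_j$ and satisfy \eqref{BalanceEqn} with $\beta_j=-b_j$. The imaginary part of that equation, at a point $p_j$ with largest imaginary part, shows that all the $p_j$ are real. So the solutions are the critical points of
\begin{equation*}
4\sum_{j<l}b_jb_l\log|p_j-p_l|-\sum_jh_jp_j
\end{equation*}
on $\set{p\in\Real^m:\sum p_j=0}$. This function has negative definite Hessian on each chamber. On the chamber $p_1>\cdots>p_m$,
\begin{equation*}
\sum_jh_jp_j=\sum_{j<m}(h_1+\cdots+h_j)(p_j-p_{j+1}).
\end{equation*}
So there is a critical point in this chamber exactly when all these partial sums are positive. No proper partial sum of the $h_j$ vanishes. Hence exactly one cyclic rotation of each ordering has this property, namely the one that begins just after the least partial sum. Thus there are $(m-1)!$ solutions, all non-degenerate. They count with the same sign, because the first component of $\Phi_0$ is holomorphic in $p$ and the second depends only on $\gamma$.
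\end{proof}

The same coordinates produce singular limits. No balancing condition is imposed on the positions or the sizes of the necks.

\begin{prop}\label{LimitProp}
Let $\mathcal S$ consist of $m\geq2$ points in a plane $P$, and let $b_1,\ldots,b_m>0$. For small $\tau>0$ there are Alexandrov embedded $(m+1)$-noids $X_\tau$ of genus zero such that, as $\tau\to0$:
\begin{enumerate}
\item $X_\tau$ converges smoothly away from $\mathcal S$ to $P$ with multiplicity $m+1$;
\item near the $j$th point of $\mathcal S$, a translate of $\tau^{-1}X_\tau$ converges to a catenoid of necksize $2b_j$.
\end{enumerate}
\end{prop}
\begin{proof}
Identify $P=\set{x_3=0}$ with $\CC$ by $z=x_1-ix_2$, and translate so that the points $p_j$ of $\mathcal S$ sum to zero. Take $\gamma_j=1/(\tau b_j)$. For small $\tau$ this is a point of $\mathcal U$, and \eqref{LinearEqn} gives $\beta_j=-\tau b_j+O(\tau^3)$ and $\alpha_j=O(\tau^2)$.

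Away from the $p_j$ we have $s\to(1,0)^T$, so after a translation $X_\tau$ converges there to $P$. For $z=p_j+\tau\zeta$ we have $s\to(1,-b_j/\zeta)^T$, which is the catenoid of necksize $2b_j$. For $z=p_j+\tau^2\zeta$ we have $\tau s\to(0,-b_j/\zeta)^T$, so $X_\tau$ converges there to a punctured horizontal plane. Finally, $|s|^2\leq C(1+\tau^2/|z-p_j|^2)$ near $p_j$. So for large $K$ the annulus $K\tau^2\leq|z-p_j|\leq1/K$ has image of diameter $O(1/K)$. Hence the punctured plane is $P\backslash\set{p_j}$.
\end{proof}

\end{document}
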